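\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\mR}{{\mathbb R}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mN}{{\mathbb N}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\hG}{{\widehat{\mathcal G}}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\e}{{\epsilon}}
\newcommand{\BG}{B\overline{\Gamma}}
\newcommand{\BD}{\overline{B{\rm Diff}}_c(\mR^n)}
\newcommand{\gv}{{\rm gv}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\Vect}{{\rm Vect}}
\newcommand{\fin}{{\rm fin}}
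\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Completeness of the Godbillon-Vey Classes in Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\BG_n$ be the classifying space for smooth, normally framed foliations of codimension $n \geq 2$. We show that the Godbillon-Vey class and the other secondary classes of degree $2n+1$ define an isomorphism $\pi_{2n+1}(\BG_n) \cong \mR^{p(n+1)-1}$, where $p$ is the partition function. The same induction shows that the lower homotopy groups vanish. Thus, framed foliations of a closed $(2n+1)$-manifold with homotopic normal frames are concordant exactly when these classes agree. The proof uses infinite sums of cycles of diffeomorphisms which tend rapidly to the identity, a decomposition into plane waves, and a Newton iteration in degree two.
\end{abstract}

\maketitle

\tableofcontents

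\section{Introduction}\label{sec-intro}

The invariant of Godbillon and Vey \cite{GV} of a foliation of codimension $n$ is a real cohomology class of degree $2n+1$. It belongs to the family of secondary classes. For foliations with framed normal bundle, these are indexed by the continuous cohomology of the Lie algebra $\fa_n$ of formal vector fields on $\mR^n$ \cite{BH,Fuks}. This cohomology vanishes in degrees $1, \ldots, 2n$, and has dimension $p(n+1)-1$ in degree $2n+1$. We call the classes of this degree the \emph{Godbillon-Vey classes}, and regard them as one class $GV$ with coefficients in the dual space $V$ of $H^{2n+1}(\fa_n)$.

Much is known about what the non-vanishing of these classes implies. In codimension one it forces a resilient leaf, by Duminy's theorem. Hurder and Langevin \cite{HL} derived this by methods of ergodic theory, and their work starts from the problem of understanding what the invariant measures. The classes also take a continuum of values, as shown by Thurston \cite{Th72}, Heitsch \cite{Heitsch} and Rasmussen \cite{Rasmussen}.

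We consider the complementary problem, of what these classes fail to measure. Let $\BG_n$ be the classifying space of framed $C^{\infty}$ Haefliger structures of codimension $n$. Haefliger \cite{Hae71} showed that it is $n$-connected, and Thurston \cite{Th74a} that it is $(n+1)$-connected. They conjectured that it is $2n$-connected. The bound $2n-1$ was announced in \cite{Meigniez}, but the later accounts \cite{Nariman,NY} treat the conjecture as open, and we do not use this announcement. The group $\pi_{2n+1}(\BG_n)$ lies one step beyond the conjecture, and is the first on which the secondary classes are non-zero. Our main result computes it.

\begin{thm}\label{thm-main}
Let $n \geq 2$. Then $\pi_j(\BG_n) = 0$ for $j \leq 2n$, and
$$ GV \colon \pi_{2n+1}(\BG_n) \longrightarrow V \cong \mR^{p(n+1)-1} $$
is an isomorphism.
\end{thm}

It follows that homotopy classes of maps to $\BG_n$ from a manifold $M$ of dimension $2n+1$ correspond to elements of $H^{2n+1}(M;V)$. Thurston's classification of foliations up to concordance \cite{Th74b} then gives:

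\begin{cor}\label{cor-concordance}
Let $M$ be a closed manifold of dimension $2n+1$, with $n \geq 2$, and fix a homotopy class of fields of $n$-frames on $M$. The smooth framed foliations of codimension $n$ whose normal frames lie in this class are classified up to framed concordance by $GV \in H^{2n+1}(M;V)$, and every value occurs.
\end{cor}

For $n=2$ the Godbillon-Vey classes are $h_1c_1^2$ and $h_1c_2$. Hurder \cite{Hurder} proved that they vanish if almost every leaf has subexponential growth. This gives a homotopical form of the Moussu--Pelletier--Sullivan conjecture discussed in \cite{HL}.

\begin{cor}
If almost every leaf of a smooth framed codimension-two foliation of a closed $5$-manifold has subexponential growth, then its classifying map to $\BG_2$ is null-homotopic.
\end{cor}

Here is the plan of the proof. By the Mather--Thurston theorem, we must study cycles of diffeomorphisms of degree $k \leq n+1$. Near the identity, and modulo a small error, the diffeomorphism group is nilpotent, so its homology is that of a Lie algebra. We use this in Section~\ref{sec-nilpotent} to show that a cycle with vanishing invariants bounds up to an arbitrarily small error. The differences between successive errors form an infinite series, which we want to sum by placing its terms in disjoint balls, as in Section~\ref{sec-sums}.

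The difficulty is that the errors are conjugated by diffeomorphisms which are too large to be placed in these balls. Such a conjugation is harmless if the diffeomorphisms commute with the translations in some direction. We show in Section~\ref{sec-waves} that cells of dimension less than $n$ can be assumed to have such a direction, and this suffices for $k \leq n$. For $k = n+1$ one obstruction remains, a product of a cell of dimension $n$ with a very small $2$-cycle. It is removed by the iteration in Section~\ref{sec-newton}. The proof is completed in Section~\ref{sec-proof}. It does not cover codimension one, or finite differentiability.

Infinite repetition in disjoint balls goes back to Mather \cite{Mather71}, and was developed by Tsuboi \cite{Tsuboi}. The use of nilpotent quotients and of ideals of sequences is modeled on the works \cite{SW,CT} in algebraic $K$-theory. The treatment of real coefficients by binary expansions resembles that of Clausen and Scholze \cite{Scholze}. The iteration follows Moser's scheme.

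\section{Basic notions}\label{sec-basics}

Throughout, $n \geq 2$, and $B \subset \mR^n$ is the open unit ball, which we also regard as a subset of $\mT^n = \mR^n/2\pi\mZ^n$. For a diffeomorphism $g$, let $\|g\|_r$ be the $C^r$-norm of $g - {\rm id}$. We often use the standard estimate
\begin{equation}\label{eq-tame}
\|g_1 \cdots g_m\|_r \leq C_r \sum \|g_l\|_r \qquad {\rm if} \quad \sum \|g_l\|_1 \leq 1/2 ,
\end{equation}
where $C_r$ does not depend on $m$.

\subsection{Bar complexes}
For a discrete group $G$, let $C(G)$ be the normalized bar complex, and $\widetilde C(G)$ its part of positive degree. A simplex is a tuple $(g_0, \ldots, g_p)$ modulo right multiplication, and its \emph{edges} are the $g_ag_b^{-1}$. We also use the bar notation $[g|h]$. The \emph{length} of a chain is the sum of the absolute values of its coefficients. For $N$ normal in $G$, set
$$T(G,N) = \ker \{ C(G) \to C(G/N)\} .$$
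By the Hochschild--Serre spectral sequence, if $\widetilde H_j(N) = 0$ for $j<k$, then
\begin{equation}\label{eq-HS}
H_j(T(G,N)) = 0 \ \ {\rm for} \ j<k, \qquad H_k(T(G,N)) = H_k(N)_G .
\end{equation}

The space $\BD$ is the singular complex of ${\rm Diff}^{\infty}_c(\mR^n)$ modulo right multiplication. The Mather--Thurston theorem \cite{Th74a,Mather76} states that the natural map $\BD \to \Omega^n \BG_n$ is an isomorphism on integral homology.

A bar simplex with $C^1$-small edges defines a \emph{straight simplex} $g_t = \sum t_a g_a$ in $\BD$. Barycentric subdivision ${\rm Sd}$, and its standard chain homotopy to the identity, preserve straight simplices. After subdivision and a linear homotopy, every cycle of $\BD$ is straight.

\subsection{Families}
An \emph{index set} is a set $I$ with a weight $w \colon I \to [2,\infty)$. A function on $I$ is \emph{tempered} if it is $O(w^C)$ for some $C$, is \emph{subpolynomial} if it is $O(w^{\delta})$ for all $\delta>0$, and is \emph{rapid} if it is $O(w^{-C})$ for all $C$. We write $w^{o(1)}$ for a subpolynomial function. A \emph{family} is defined on a set $\{w \geq w_0\}$, and two families are identified if they agree for large $w$.

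Countably many subpolynomial functions are dominated, up to constants, by a single one, and the same holds for rapid functions. Hence, given countably many rapid functions, there is a decreasing rapid function $\ell(w) \geq e^{-w}$ such that all of them are $O(\ell^{\infty})$, that is, $O(\ell^C)$ for every $C$. We call $\ell$ a \emph{slow scale} for these data.

For $a>0$, let $\cG_a(I)$ be the group of families of diffeomorphisms, supported in a fixed compact subset of $B$, such that $w^a\|g\|_r$ is subpolynomial for every $r$. Set
$$ \cG = \bigcup_{a>0} \cG_a , \qquad \cK = \bigcap_{a>0} \cG_a .$$
The families in $\cG$ are called \emph{small}, and those in $\cK$ are called \emph{rapid}. The same terms are used for diffeomorphisms of $\mT^n$, for maps and for numbers. The subgroups $\cG_a$ and $\cK$ are normal in $\cG$.

For a family $W$ of proper linear subspaces of $\mR^n$, let $\cK_W \subset \cK$ consist of the families supported within a rapid distance of $W$. Thus the supports of a family in $\cK_0$ shrink rapidly to the origin.

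\section{The Godbillon-Vey classes}\label{sec-GV}

\subsection{Lie algebra homology}
For a Lie algebra of vector fields, $C(\cdot)$ denotes the Chevalley--Eilenberg chain complex, formed with completed tensor products over $\mR$. A $(2n+1)$-cocycle $c$ of $\fa_n$ defines an $(n+1)$-cocycle on compactly supported fields, by
\begin{equation}\label{eq-gv}
 (X_0, \ldots, X_n) \mapsto \int_{\mR^n} c(j_xX_0, \ldots, j_xX_n, \partial_1, \ldots, \partial_n) \, dx .
\end{equation}
Here $j_x$ is the Taylor series at $x$. The coboundary of the integrand is the divergence of a local expression. A choice of cocycles representing a basis gives a $V$-valued cocycle $\gv$.

We use the following results of Gelfand and Fuks; see \cite[Chapter~2]{Fuks} and \cite{Hae76,BS}. The continuous cohomology of $\Vect(\mR^n)$ is $H^*(\fa_n)$, which is finite dimensional. That of $\Vect(S^n)$ is finite dimensional in each degree, and vanishes in degrees $1, \ldots, n$. In degree $n+1$ it is isomorphic to $H^{2n+1}(\fa_n)$, by classes whose restrictions to the fields supported in a chart are given by \eqref{eq-gv}.

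\begin{prop}\label{prop-Lie}
For $1 \leq j \leq n+2$ there is a continuous $j$-cocycle $\omega_j$ on the fields supported in $\overline B$, with values in a finite dimensional space $V_j$, such that for each open ball $U \subset B$:
\begin{enumerate}
\item $\omega_j$ induces an isomorphism $H_j(\Vect_c(U)) \cong V_j$;
\item a bounded set of $j$-cycles on which $\omega_j$ vanishes, supported in a compact subset of $U$, is the boundary of a bounded set of chains supported in a compact subset of $U$.
\end{enumerate}
We have $V_j = 0$ for $j \leq n$, and $\omega_{n+1} = \gv$. For $j \leq n$ the same holds for a disjoint union of two balls.
\end{prop}
\proof
Regard $U$ as a ball in $S^n$. Let $\fs = \Vect(S^n)$, and let $\fh$ be the ideal of fields supported in a closed ball of $U$. All direct limits are taken over these closed balls. The complexes of $\fs$ and $\Vect(\mR^n)$ consist of nuclear Fr\'echet spaces, and their duals have finite dimensional cohomology. So their homology is dual to that cohomology.

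The maps between the quotients $\fs/\fh$ factor through the algebras of all vector fields on open discs. Hence $\varinjlim H_j(\fs/\fh)$ is finite dimensional, and vanishes for $1 \leq j \leq 2n$. Let $F = \varinjlim \ker\{C(\fs) \to C(\fs/\fh)\}$. Its homology is finite dimensional in each degree, and equals that of $\fs$ in degrees $1, \ldots, 2n-1$.

Suppose that all elements of a closed space of cycles of $\fh$ bound in the limit. By Baire's theorem they bound in one larger ball, so this space is the image of a Fr\'echet space of chains. Surjections of Fr\'echet spaces lift compact sets, and remain surjective after completed tensor product with a nuclear Fr\'echet space. In particular, (1) implies (2).

Filter $F$ by the number $p$ of factors outside $\fh$. The graded pieces are the limits of $C_p(\fs/\fh) \widehat\otimes C_q(\fh)$, with $q \geq 1$. The differential $E^1_{1,q} \to E^1_{0,q}$ is zero by Cartan's formula, since a field acting on $\fh$ can be cut off inside $U$. By the preceding paragraph, a row of $E^1$ vanishes if its first term does. By induction, $H_q(\Vect_c(U)) \cong H_q(\fs)$ for $q \leq n+1$. Next, $E^2_{2,n+1} = \varinjlim H_2(\fs/\fh) \otimes V = 0$. So $H_{n+2}(\Vect_c(U))$ injects into $H_{n+2}(F)$, and is finite dimensional.

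Isotopies act trivially on homology by Cartan's formula, so $U \subset \mR^n$ induces an isomorphism. Let $V_{n+2} = H_{n+2}(\Vect_c(\mR^n))$. On the cycles supported in $\overline B$, the map to $V_{n+2}$ has closed kernel, by Baire's theorem and the open mapping theorem. Extend it to all chains by the Hahn--Banach theorem to obtain $\omega_{n+2}$. The last assertion follows from $C(\fh \oplus \fh') = C(\fh) \widehat\otimes C(\fh')$.
\endproof

For a straight $p$-simplex, let $\theta = dg_t \circ g_t^{-1}$ be its Maurer--Cartan form, and let $\Phi = \pm \frac{1}{p!}\int \theta^p$. With the usual signs, $\Phi$ is a chain map to the Chevalley--Eilenberg complex. We write $\omega_j$ and $\gv$ also for their compositions with $\Phi$. Up to a universal factor, the value of $\gv$ on a cycle is the integral of $GV$ over the associated foliated product.

\subsection{Reduction to rapid families}

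\begin{thm}\label{thm-families}
For every index set $I$, we have $\widetilde H_k(\cK_0(I)) = 0$ for $k \leq n$, and $\gv$ is an isomorphism from $H_{n+1}(\cK_0(I))$ onto the group of rapid families in $V$.
\end{thm}

\proof[Proof of Theorem~\ref{thm-main}, assuming Theorem~\ref{thm-families}]
The space $\Omega^n\BG_n$ is a connected loop space. By the theorems of Mather--Thurston and Hurewicz, it suffices to show that $\widetilde H_k(\BD) = 0$ for $k \leq n$, and that $\gv$ is bijective in degree $n+1$. Surjectivity follows by realizing the family $2^{-i}x$, of weight $i$, for $x \in V$.

Let $z$ be a straight cycle of degree $1 \leq k \leq n+1$, with $\gv(z) = 0$ if $k = n+1$. Conjugate it by the homothety of ratio $e^{-i}$, and subdivide until all edges satisfy $\|g\|_i \leq e^{-i}$. This gives cycles $z_i$ homologous to $z$. The $p$-dimensional faces of all the $z_i$, with weight $i$, form an index set $Y_p$, over which there is a tautological simplex $\sigma_p \in C_p(\cK_0(Y_p))$.

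By induction on $p \leq \min\{k,n\}$, choose $h_p \in C_{p+1}(\cK_0(Y_p))$, with $h_0=0$, such that
$$ \partial h_p = \sigma_p - \sum (-1)^a d_a^* h_{p-1} ,$$
where the $d_a$ are the face maps. If $k \leq n$, then evaluating $h_k$ on the simplices of $z_i$ gives a straight chain with boundary $z_i$, for large $i$.

If $k = n+1$, then $z_i$ is a sum of cycles $\zeta_{i,1}, \ldots, \zeta_{i,L_i}$ of the form $\pm(\sigma - h\partial\sigma)$. Their values under $\gv$ are rapid and have sum zero. By Steinitz's rearrangement lemma, we can order them so that the partial sums of the values are rapid. Realize these partial sums by a family of cycles $e_{i,l}$. Then $\zeta_{i,l} + e_{i,l-1} - e_{i,l}$ bounds for all $l$ when $i$ is large, and so do $e_{i,0}$ and $e_{i,L_i}$. Hence $z_i$ bounds.
\endproof

We prove Theorem~\ref{thm-families} by induction on $k$. The hypothesis at stage $k \geq 1$ is
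\begin{equation}\label{eq-hyp}
\widetilde H_j(\cK_0(I)) = 0 \quad \mbox{for all $j<k$ and all $I$.}
\end{equation}

\section{Moving and summing cycles}\label{sec-sums}

In this section we assume \eqref{eq-hyp}, and write $H(I) = H_k(\cK_0(I))$.

Suppose that $\widetilde H_j(G) = 0$ for $j<d$, where $d \geq 1$. Then $\widetilde H_d(BG \wedge BG) = 0$. So every class in $H_d(G)$ comes from a class $u$ of a finitely generated subgroup $\Pi$ whose reduced diagonal vanishes. We call $u$ \emph{primitive}. If two homomorphisms $\alpha, \beta$ on $\Pi$ have commuting images, then $(\alpha\beta)_*u = \alpha_*u + \beta_*u$.

We use this as follows. Let $\alpha_0, \ldots, \alpha_M$ be homomorphisms from $\Pi$ to a group of diffeomorphisms, with disjoint supports. Suppose that one element $\psi$ of the group conjugates each $\alpha_l$ to $\alpha_{l+1}$. Then $\psi$ conjugates $\alpha_0\beta$ to $\beta\alpha_M$, where $\beta = \alpha_1 \cdots \alpha_{M-1}$, and so
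\begin{equation}\label{eq-copies}
(\alpha_0)_*u = (\alpha_M)_*u .
\end{equation}
For families, $M$ may depend arbitrarily on the index, since the norm of a product with disjoint supports is the maximum of the norms.

\begin{prop}\label{prop-move}
For every family $W$ of proper subspaces, $\cK_0 \subset \cK_W$ is an isomorphism on $H_d$ for $d \leq k$. Write points as $(y,s) \in W \times W^{\perp}$. Conjugation by a rapid family, or by a family $(y,s) \mapsto (g(y), \lambda s)$ with $g$ and $\lambda - 1$ small, acts trivially on $H_k(\cK_W)$.
\end{prop}
\proof
A rapid family can be cut off at a slow scale around the supports of finitely many elements of $\cK_W$. So it acts on these by an inner automorphism.

Assume inductively that $\widetilde H_j(\cK_W) = 0$ for $j<d$, and let $u \in H_d(\Pi)$ be primitive. Let the elements of $\Pi$ be supported within the rapid distance $b>0$ of $W$. Take a slow scale $\ell$ for $b$ and for the norms of these elements, and let $\cK_W^{\ell}$ be the subgroup of families with all norms $O(\ell^{\infty})$.

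Choose a unit vector $v \perp W$, and let $\tau$ be the translation by $\ell v$. Put $M = \lfloor \ell/3b \rfloor$. The translation by $\ell v/M$, cut off at the scale $\ell$, is an element $\psi \in \cK_W^{\ell}$. By \eqref{eq-copies},
\begin{equation}\label{eq-translate}
 u = \tau_* u \quad {\rm in} \ H_d(\cK_W^{\ell}) .
\end{equation}

Let $\gamma$ be either the homothety of ratio $\ell$, or a map $(g(y),\lambda s)$ as in the statement. In coordinates $(x',t) \in v^{\perp} \times \mR v$, it has the form $(\gamma_1(x'), \lambda t)$. Join $\gamma_0 = {\rm id}$ to $\gamma_1$ by homotheties in the first case, and linearly in the second. Let $\chi$ be a smooth non-decreasing function, equal to $0$ for $t \leq 1/4$ and to $1$ for $t \geq 3/4$. With $\chi = \chi(t/\ell)$, set
$$ G(x',t) = \big(\gamma_{\chi}(x'), \ (1-\chi)t + \chi \cdot (\ell + \lambda(t-\ell))\big) .$$
This is a diffeomorphism. On bounded sets, each derivative of $G$ and of $G^{-1}$ is bounded by a power of $1/\ell$. Conjugation by $G$ therefore maps $\cK_W^{\ell}$ into $\cK_W$. Also, $G$ is the identity near $t=0$, and equals $\tau\gamma\tau^{-1}$ near $t = \ell$. Applying $G$ to \eqref{eq-translate} gives $u = \tau_*\gamma_*u = \gamma_*u$ in $H_d(\cK_W)$.

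The homothety conjugates $\Pi$ into $\cK_0$, so $H_d(\cK_0) \to H_d(\cK_W)$ is onto. This continues the induction. If a cycle of $\cK_0$ bounds in $\cK_W$, then its image under a slow homothety bounds in $\cK_0$. By the case $W=0$, so does the cycle itself.
\endproof

A map of index sets $J \to I_0$ is \emph{summable} if it does not increase weights, and if each fiber has at most $t^C$ elements of weight at most $t$, for a fixed $C$.

\begin{prop}\label{prop-sum}
To each summable map there is associated a homomorphism $S \colon H(J) \to H(I_0)$. It is additive over finite partitions of $J$, is unchanged if the weights on $J$ are changed by a bounded factor, and is the identity for $J = I_0$. If $k = n+1$, then $\gv(Su)$ is the sum of $\gv(u)$ along the fibers.
\end{prop}
\proof
Let $u \in H_k(\Pi)$ be primitive, with $\Pi \subset \cK_0(J)$ supported in balls of rapid radius $b_j > 0$. A \emph{placement} consists of rapid functions $a_j \geq \ell_j$, with $b = O(\ell^{\infty})$, such that the intervals $[a_j - \ell_j, a_j + \ell_j]$ are disjoint in each fiber. To obtain one, take a slow scale $\ell$, order each fiber by weight, and put $a_j = 3\sum_{j' \geq j} \ell_{j'}$.

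For $g \in \Pi$, translate $g_j$ to the point $a_je_1$, and take the product over each fiber. The supports are disjoint and the norms are rapid, so the product converges in $C^{\infty}$. This defines a homomorphism $\Pi \to \cK_0(I_0)$, and we let $Su$ be the image of $u$.

Let $(a',\ell')$ be another placement. The $\ell_j$-neighborhoods of the segments from $a_je_1$ to $a_je_1 + a_j'e_2$ are disjoint. Divide each segment into equal steps of length between $3b_j$ and $6b_j$. The translations by one step, cut off in these neighborhoods, combine to an element $\psi \in \cK_0(I_0)$. The proof of \eqref{eq-copies} shows that the positions $a_je_1$ and $a_je_1 + a_j'e_2$ give the same class. In the same way, so do the positions $a_j'e_2$. Hence $Su$ does not depend on the placement. Any finite set of relations among classes holds in one subgroup $\Pi$, so $S$ is a well-defined homomorphism.

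Additivity over partitions follows from primitivity. For $J = I_0$, the map is conjugation by a rapid translation. The last claim holds because \eqref{eq-gv} is local and translation invariant.
\endproof

\section{Controlled chains}\label{sec-control}

A chain of the group $\cG(I)$ is a family of chains of bounded length. We also need families whose length grows with the weight. Fix one of the two growth conditions, tempered or subpolynomial, and call it \emph{moderate}.

Let $\cI_I$ be the category of sets $J \to I$ whose fibers have moderate cardinality, with the weight pulled back from $I$. Groups such as $\cG$ and $\cG/\cK$ are presheaves on $\cI_I$. Let $\mZ\langle J \rangle$ be the group of moderate families of integers on $J$. It is covariant in $J$, by summation along fibers. For a presheaf $M$ of abelian groups, let
$$ \Sigma M = \Sigma_I M = M \otimes_{\cI_I} \mZ\langle - \rangle $$
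be the tensor product of functors, and let $L\Sigma$ be its left derived functor. The free abelian presheaf represented by $J$ is projective, and is sent to $\mZ\langle J\rangle$.

A complex $M$ of presheaves is \emph{$d$-connective} if $H_j(L\Sigma_J M) = 0$ for all $j<d$ and all $J \in \cI_I$. It is \emph{null} if this holds for all $d$. A map with null cone is an \emph{equivalence}. A \emph{stalk} of a presheaf is its direct limit over the members of an ultrafilter on some $J$, along which $w \to \infty$.

\begin{lemma}\label{lem-control}
Let $X$ be a presheaf of sets.
\begin{enumerate}
\item If $X$ takes finite colimits to limits, then $L\Sigma\, \mZ[X] = \Sigma\, \mZ[X]$ is the filtered colimit of the groups $\mZ\langle J\rangle$ over the pairs $(J, x \in X(J))$.
\item Let $M(J) = \bigoplus_{x \in X(J)} M_x(J)$, where $x \mapsto M_x$ is a complex of presheaves on the category of such pairs. If each $M_x$ is $d$-connective over its $J$, then $M$ is $d$-connective. In particular, derived tensor product with any presheaf preserves $d$-connectivity.
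\item A complex whose stalks have no homology below degree $d$ is $d$-connective.
\end{enumerate}
\end{lemma}
\proof
In (1) the category of pairs is filtered, so $X$ is a filtered colimit of representable presheaves.

In (2), $M$ is the homotopy colimit, over the pairs $(J,x)$, of the complexes induced from $M_x$ along $\cI_J \to \cI_I$. Indeed, the category of pairs under a given pair has an initial object. The functor $L\Sigma_I$ takes the induced complex to $L\Sigma_J M_x$. For the tensor product, resolve by presheaves of the form $\mZ[X]$.

For (3), it suffices to show that a presheaf with zero stalks is null. Each of its sections vanishes on the pieces $J_1, \ldots, J_m$ of a finite partition of some set $\{w \geq w_0\} \subset J$. So it has a resolution by sums of presheaves $N$, where $N$ is free on the maps to $J$ modulo those which factor through some $J_a$. The \v{C}ech resolution shows that $N$ is null, because $\mZ\langle J\rangle = \bigoplus \mZ\langle J_a\rangle$ and $\mZ\langle\emptyset\rangle = 0$.
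\endproof

Condition (1) holds for $\cG/\cK$, and in the subpolynomial case for $\cG_a/\cG_b$. Indeed, the classes of a coequalizer have moderate size, and by \eqref{eq-tame} a product of moderately many errors is again an error of the same kind. The same argument applies to all the quotients and coset spaces to which we apply (1).

Thus an element of $\Sigma C(\cG/\cK)$ is a family of chains of moderate length, in which simplices that agree modulo $\cK$ may be cancelled. The complex $L\Sigma\, T(\cG,\cK)$ is the kernel of the surjection $\Sigma C(\cG) \to \Sigma C(\cG/\cK)$. We call its elements \emph{thin chains}.

By (1), a cycle is carried by a semi-simplicial object $Y$ of $\cI_I$. We can take the set of $p$-cells of $Y$ as a new index set, and so fill one cycle for each cell, with uniform bounds. We call this a \emph{cellwise} construction.

\section{Nilpotent approximation}\label{sec-nilpotent}

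\subsection{Finite precision}
In this subsection, moderate means subpolynomial. Let $\fg_a$ be the Lie algebra of families of vector fields with all norms $w^{-a+o(1)}$, either on $\mT^n$ or with supports in a fixed compact subset of $B$. Define $E^p_a$ in the same way for Chevalley--Eilenberg $p$-chains. For $b>a$, the algebra $\fv = \fg_a/\fg_b$ is nilpotent. By Taylor's formula, time-one maps identify its Campbell--Hausdorff group with $\cG_a/\cG_b$.

On $\mT^n$, let $\{e_{\beta}\}$ be the real Fourier basis of vector fields. Modulo $\fg_b$, each element of $\fg_a$ has subpolynomial frequencies. Let $\Omega_a$ be the presheaf of pairs $(l,\beta)$, where $l \in \mN$ and the frequency of $\beta$ are subpolynomial, and $2^{-l} \leq w^{-a+o(1)}$. Let $U_a \subset \fg_a$ consist of the finite sums of families $q\,2^{-l}e_{\beta}$, where $(l,\beta) \in \Omega_a$ and $q$ takes finitely many rational values. Write $t$ for the shift $l \mapsto l+1$. On stalks, we have $U_a \cap \fg_b = U_b$, and an exact sequence
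\begin{equation}\label{eq-binary}
0 \to \mQ[\Omega_a] \xrightarrow{\ 1-2t\ } \mQ[\Omega_a] \to U_a \to 0 .
\end{equation}
To see both claims, fix $\beta$, and group the terms whose exponents have bounded differences along the ultrafilter. The first group with non-zero sum dominates the others.

For a family $W$ of subspaces, let $\fv_W \subset \fv$ consist of the fields with frequencies in $W$. Let $\fv_W^{\fin}$ consist of those with a bounded number of frequencies.

\begin{lemma}\label{lem-comb}
On $\mT^n$, the maps $\mZ[\fv/U_a] \to \mZ$ and $\mZ[\fv_W/\fv_W^{\fin}] \to \mZ$ are equivalences.
\end{lemma}
\proof
The presheaf $\mZ[\fv/U_a]$ is resolved by the chains on tuples of $\fv$ with differences in the image of $U_a$. Let $Y$ carry a cycle of this complex. Represent its vertices by Fourier polynomials of subpolynomial degree, with coefficients in $2^{-l_1}\mZ$, where $2^{-l_1} \approx w^{-b}$. Erase their binary digits simultaneously, treating one coefficient after another, and starting from the last digit. This takes subpolynomially many steps, and each step changes a vertex by an element of $U_a$.

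We check that edges remain edges. The difference of two adjacent vertices is $\xi + \eta$, with $\xi \in U_a$ and $\eta \in \fg_b$. Suppose that the coefficient of $e_{\beta}$ has been rounded to a multiple of $2^{-l}$. The untouched coefficients contribute an element of $U_a + \fg_b$. The difference $\Delta \in 2^{-l}\mZ$ of the rounded coefficients is within $2^{1-l} + |\eta_{\beta}|$ of $\xi_{\beta}$. Where $2^{-l} \leq |\eta_{\beta}|$, this discrepancy lies in $\fg_b$. Elsewhere, $\Delta$ differs from the sum of the terms of $\xi_{\beta}$ with exponent at most $l$ by $q\,2^{-l}$, with $q$ in a finite set of rationals.

The prisms of the successive steps therefore contract $Y$ to the vertex $0$. The same contraction proves the second claim.
\endproof

We recall a standard fact \cite[\S 8]{Sullivan}, \cite{Getzler}. For a nilpotent Lie algebra $\fq$ over $\mQ$, the flat polynomial $\fq$-valued $1$-forms on simplices form a $K(\exp \fq,1)$. Integration of the powers of these forms is an isomorphism from its reduced integral homology to the reduced homology of $\Lambda^*_{\mQ}\fq$. The infinite dimensional case follows by direct limits.

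Modulo $\fg_b$, the Maurer--Cartan form of a straight simplex is polynomial, and has the given edges as holonomy. Hence $\Phi$ lifts to a natural quasi-isomorphism of presheaves
\begin{equation}\label{eq-Malcev}
\widetilde C(\cG_a/\cG_b) \to \Lambda_{\mQ}^{* \geq 1}\, \fv .
\end{equation}

\begin{lemma}\label{lem-tensor}
For $p \geq 1$, the natural map $L\Sigma\, \Lambda^p_{\mQ}(\fg_a/\fg_b) \to E^p_{pa}/E^p_b$ is an isomorphism on the homology pro-groups indexed by $b \to \infty$.
\end{lemma}
\proof
It suffices to treat tensor powers. We first work on $\mT^n$. Let $N = \fv/U_a$. By Lemmas~\ref{lem-comb} and \ref{lem-control}(2), the complex $\widetilde C(N)$ is null. By the fact just recalled, it is naturally quasi-isomorphic to $\Lambda^{* \geq 1}_{\mQ} N$ with zero differential. So $N$ is null, and we may replace $\fv$ by $U_a/U_b$.

By \eqref{eq-binary}, $L\Sigma(U_{a_1} \otimes \cdots \otimes U_{a_p})$ is the Koszul complex of $1-2t_1, \ldots, 1-2t_p$, acting on families of polynomials. Substitute $t_q = 1/2$ for one variable after another. Multiplication by $1-2t$ is injective. If $\sum x_l 2^{-l} = 0$, then
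\begin{equation}\label{eq-carry}
\sum x_l t^l = (1-2t) \sum y_l t^l , \qquad y_l = - \sum_{l'>l} 2^{l-l'} x_{l'} = \sum_{l' \leq l} 2^{l-l'} x_{l'} .
\end{equation}
So the division increases neither norms nor denominators. The Koszul complex thus has homology only in degree $0$. By binary expansion, this homology is the subgroup $D_c \subset E^p_c$, where $c = \sum a_q$, of Fourier polynomials of subpolynomial degree whose coefficients, up to a fixed denominator, have subpolynomially many binary digits.

It follows that $L\Sigma (U_a/U_b)^{\otimes p}$ is the total complex of a cube of inclusions, with entries $D_{(p-q)a+qb}$ in degree $q$. Compare it with the cube with the same entry in degree $0$ and all other entries $D_b$, whose homology is $D_{pa}/D_b = E^p_{pa}/E^p_b$. The first cube maps to the second, and the second maps to the first with $b$ replaced by $b/p$. This proves the lemma for $\mT^n$.

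The statement uses only the linear structure of the space of fields. The inclusion of the fields supported in one closed ball into those supported in a larger ball factors through $\Vect(\mT^n)$, by a cut-off function. The compactly supported case follows by a direct limit.
\endproof

\begin{prop}\label{prop-finite}
Let $1 \leq j \leq n+2$ and $0<a<s$.
\begin{enumerate}
\item For $b$ large, each cycle of $\Sigma C_j(\cG_a/\cG_b)$ on which $|\omega_j| \leq w^{-b+o(1)}$ bounds in $\Sigma C(\cG_{a/2}/\cG_s)$.
\item Each family in $V_j$ of size $w^{-ja+o(1)}$ is, up to $w^{-s+o(1)}$, the value of $\omega_j$ on a cycle of $\Sigma C_j(\cG_a/\cG_s)$.
\end{enumerate}
Here $B$ may be replaced by a smaller ball or, for $j \leq n$, by two disjoint balls.
\end{prop}
\proof
By \eqref{eq-Malcev} and Lemma~\ref{lem-tensor}, it suffices to prove this for the complexes $E^p_{pa}/E^p_b$. Then (2) is clear. For (1), let $x \in E^j_{ja}$ with $\partial x \in E^{j-1}_b$. By Proposition~\ref{prop-Lie}, we can correct $x$ by an element of $E^j_b$ so that $\partial x = 0$ and $\omega_j(x) = 0$. By the same proposition, $x$ is then the boundary of an element of $E^{j+1}_{ja} \subset E^{j+1}_{(j+1)a/2}$.
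\endproof

\subsection{Infinite precision}
From now on moderate means tempered, unless we say otherwise.

\begin{prop}\label{prop-infinite}
Let $1 \leq k \leq n+2$. A cycle of $\Sigma C_k(\cG/\cK)$ on which $\omega_k$ is rapid is a boundary. Each tempered family in $V_k$ is, up to a rapid error, the value of $\omega_k$ on a cycle of $\Sigma C_k(\cG/\cK)$.
\end{prop}
\proof
Let the cycle $c$ have length at most $w^C$. Let it be carried by $Y$, with edges in $\cG_a$ supported in a ball $U$ with $\overline U \subset B$. We work in $U$. We first show that for each $s$, the cycle $c$ bounds modulo $\cG_s$ a chain of length $w^{C+o(1)}$ with edges in $\cG_{a/2^k}$.

Put $a_j = 2^{1-j}a$, and choose $b_1 \gg \cdots \gg b_{k+1} = s$ according to Proposition~\ref{prop-finite}. Cycles of degree $j$ are taken in $\cG_{a_j}/\cG_{b_j}$, and filled in $\cG_{a_{j+1}}/\cG_{b_{j+1}}$. For each basis vector $v$ of $V_j$, choose cycles $e_l$ of value $2^{-l}v$, for $l_0 \leq l \leq l_1$. Here $2^{-l_1} \approx w^{-b_j}$, and $2^{-l_0} = w^{-ja_j+o(1)}$ exceeds the values met below. Choose fillings of the cycles $e_l - 2e_{l+1}$ and of $e_{l_1}$.

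These choices define a chain map $\iota$ from an abstract free complex $D$, with one generator for each $e_l$ and one for each filling. Its differential is injective on the span of the fillings. By \eqref{eq-carry}, a combination of the $e_l$ of length $Lw^{o(1)}$, whose formal value is $O(L2^{-l_1})$, bounds in $D$ a chain of length $Lw^{o(1)}$.

We construct cellwise, in positive degrees, a chain map $\pi$ from the chains of $Y$ to $D$, and a homotopy $h$ with $\partial h + h \partial = {\rm id} - \iota\pi$. Given a $j$-cell $\sigma$, let $d_{\sigma}$ be the combination of fillings with boundary $\pi\partial\sigma$. Then $\sigma - h\partial\sigma - \iota d_{\sigma}$ is a cycle. The binary expansion of its value gives a combination $e_{\sigma}$ of the $e_l$. Set $\pi\sigma = d_{\sigma} + e_{\sigma}$, and obtain $h\sigma$ from Proposition~\ref{prop-finite}(1).

To justify this, let $z$ be a $j$-cycle of $Y$ of length $L$, with $\omega_j(z)$ rapid. The terms $d_{\sigma}$ cancel in $\pi z$, by injectivity, and the terms $h \partial \sigma$ cancel as well. So $\pi z$ is a combination of the $e_l$ with formal value $O(L2^{-l_1})$, and it bounds in $D$ a chain of length $Lw^{o(1)}$. Applied to the boundaries of the $(j+1)$-cells, this supplies the next $d_{\sigma}$, with subpolynomial length. Applied to $z = c$, it gives the required filling of $c$.

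Now let $s \to \infty$ slowly with $w$. More precisely, use the filling for $s$ only where $w$ is so large that its length is at most $w^{C+1}$, its edges have $C^s$-norm at most $w^{-a/2^{k+1}}$, and the simplices to be cancelled differ by at most $w^{-s/2}$ in the $C^s$-norm. The result is a filling in $\Sigma C(\cG/\cK)$.

For the second claim, write the family as $Mx$, with $M$ a tempered integer and $|x| \leq w^{-k}$. Take $M$ times a cycle of value $x$ from Proposition~\ref{prop-finite}(2), and let $s \to \infty$ in the same way.
\endproof

\section{Plane waves}\label{sec-waves}

Fewer than $n$ Fourier modes are all invariant under translation in some direction. To use this for compactly supported diffeomorphisms, we extend them periodically, and keep a record of the unwanted copies.

Let $\hG$ be the group of tuples $(\pi_0, \ldots, \pi_n)$ of small families on $\mT^n$ with $\pi_a\pi_0^{-1} \in \cG$ for all $a$. It acts on $\mR^n$ as follows. On $B + \nu$, where $\nu \in 2\pi\mZ^n$ has its first non-zero coordinate in position $a$, it acts by $\pi_a$. Everywhere else, including on $B$, it acts by $\pi_0$. We embed $\cG$ in $\hG$ by $g \mapsto (g, {\rm id}, \ldots, {\rm id})$. This respects the actions on $\mR^n$, and $\cK$ is normal in $\hG$.

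For a family $W$ of subspaces, let $A_W \subset \hG$ be defined by two conditions: $\pi_0 - {\rm id}$ has all its frequencies in $W$, and $\pi_a = \pi_0$ whenever the coordinate vector $e_a$ is not in $W$. Let $\hG_W$ be the product of $A_W$ with the normal subgroup of rapid elements of $\hG$.

For a functor $W \mapsto M_W$, let $\hocolim M_W$ be the total complex of $\bigoplus M_{W_0}$, summed over the chains $W_0 \subset \cdots \subset W_p$ of families of \emph{proper} subspaces. Let $P$ be the cone of
$$ \hocolim \, \mZ[\hG/\hG_W] \longrightarrow \mZ .$$

\begin{prop}\label{prop-waves}
The complex $P$ is $n$-connective.
\end{prop}

We first prove an algebraic version.

\begin{lemma}\label{lem-cosets}
Let $\fq = \bigoplus \fq_{\alpha}$ be a nilpotent Lie algebra over $\mQ$, whose summands are labeled by vectors in an $n$-dimensional space over some field. Assume that for each subspace $W$, the sum $\fq_W$ of the summands with label in $W$ is a subalgebra. Assume also that $\fq$ has a finite central series, compatible with the decomposition, in which each factor has a single label. Let $Q = \exp\fq$ and $Q_W = \exp\fq_W$. Then the cone of $\hocolim \mZ[Q/Q_W] \to \mZ$ has no homology below degree $n$.
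\end{lemma}
\proof
Each simplex of $BQ$ lies in $BQ_W$ for a least $W$. Let $\partial_W$ be the union of the $BQ_{W'}$ with $W' \subsetneq W$. We claim that $H_j(BQ_W, \partial_W) = 0$ for $j < \dim W$, with all local coefficients. The lemma is the case of the whole space, with coefficients $\mZ[Q]$.

We use induction on the length of the series. The claim is clear for the trivial group. Let $Z \subset Q$ be the last term, and $m$ its label. If $m \notin W$, the pair is unchanged by passing to $Q/Z$.

Let $m \in W$. Then $BQ_W \to B(Q_W/Z)$ is a fibration. Let $\partial'$ be the preimage of the subcomplex $\partial_W$ of the base. By induction, $(BQ_W, \partial')$ has the required property. Filter $(\partial', \partial_W)$ by the dimension of the least subspace $W'$ of the image of a simplex. The simplices over $W'$ lie in $B(Q_{W'}Z)$, and so lie in $\partial_W$ unless $W' + \langle m\rangle = W$. In that case $m \notin W'$, and the graded piece is the pair $(BQ_{W'}, \partial_{W'}) \times (BZ, *)$. It has no homology below degree $\dim W' + 1 = \dim W$.
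\endproof

\proof[Proof of Proposition~\ref{prop-waves}]
We first use subpolynomial growth, and replace $\hG$ by its nilpotent subquotient $Q = \hG_a/\hG_s$. Let $Q_W$ be the image of $A_W \cap \hG_a$. Let $Q^{\fin}$ and $Q_W^{\fin}$ be the subgroups on which $\log \pi_0$ has a bounded number of frequencies.

Apply Lemma~\ref{lem-comb} to the layers $\fg_{la}/\fg_{(l+1)a}$, and use Lemma~\ref{lem-control}(2) along the central series. This shows that $\mZ[Q_W/Q_W^{\fin}] \to \mZ$ is an equivalence, also for $W = \mR^n$. By the same lemma, the outer maps in
$$ \hocolim \mZ[Q/Q_W] \leftarrow \hocolim \mZ[Q/Q_W^{\fin}] \to \mZ[Q/Q^{\fin}] \to \mZ $$
are equivalences. The fiber of the middle map is $\hocolim \mZ[Q^{\fin}/Q_W^{\fin}]$.

The Lie algebra of a stalk of $Q^{\fin}$ is the direct sum of the Fourier components of frequency $\pm m$, which we label by $m$, and of $n$ ideals corresponding to the $\pi_a\pi_0^{-1}$, which we label by $e_a$. The labels lie in an ultrapower of $\mR^n$. Given a finite symmetric set of frequencies, allow in the $l$-th layer only sums of at most $l$ of them. This defines a subalgebra to which Lemma~\ref{lem-cosets} applies, and these subalgebras exhaust the stalk. By Lemma~\ref{lem-control}(2) and (3), the analog of $P$ for $Q$ is $n$-connective.

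Now take a tempered cycle of $P$ of degree less than $n$, with length at most $w^C$ and elements in $\hG_a$. For each $s$, a cellwise contraction fills it modulo $\hG_s$, with length $w^{C+o(1)}$ and elements in $\hG_a$. Let $s \to \infty$ slowly, as in Proposition~\ref{prop-infinite}.
\endproof

\section{Rapid cycles of degree one and two}\label{sec-newton}

In this section we fill cycles of $\cK$ using rapid elements only. Write ${}^a\rho = a\rho a^{-1}$, and set $\Cyl(a,\rho) = [a|\rho] - [{}^a\rho|a]$, which has boundary $[\rho] - [{}^a\rho]$. In a free group, two $2$-chains with the same boundary are homologous. Hence, in any group, the following hold modulo the boundaries of universal $3$-chains:
\begin{align}
\Cyl(ab,\rho) &\sim \Cyl(b,\rho) + \Cyl(a, {}^b\rho) , \label{eq-cyl1} \\
\Cyl(a^2,\rho) &\sim \Cyl(a, \rho \cdot {}^a\rho) + [\rho \,|\, {}^a\rho] - [{}^a\rho \,|\, {}^{a^2}\!\rho] . \label{eq-cyl2}
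\end{align}
Let $\phi^t$ be a flow. Applying \eqref{eq-cyl2} $l$ times replaces $\Cyl(\phi^1,\rho)$ by a chain of length $O(l)$. Its edges are built from $\phi^{2^{-l}}$ and from products of $O(2^l)$ conjugates of $\rho$ by the maps $\phi^t$, with $0 \leq t \leq 2$. We call this \emph{doubling}.

\begin{prop}\label{prop-one}
The complex $\widetilde C(\cK)$ is $2$-connective.
\end{prop}
\proof
By \cite[Theorem~1]{HRT}, there are complete vector fields $X_1, \ldots, X_4$ on $B$, and smooth maps $\sigma_q$ from a neighborhood of the identity in ${\rm Diff}^{\infty}_c(B)$ to this group, with $\sigma_q({\rm id}) = {\rm id}$ and $g = \prod [\sigma_q(g), \exp X_q]$. Smooth maps are locally Lipschitz on the Banach space spanned by a bounded disc. So $\sigma_q(g) \in \cK$ for $g \in \cK$.

Thus $[g]$ is the boundary of a sum of four chains $\pm\Cyl(\exp X_q, \rho_q)$, with $\rho_q \in \cK$, and of a chain of $\cK$. Cut off the $X_q$ outside a large compact subset of $B$. Apply doubling, with $2^{-l}$ comparable to a slow scale. The resulting chain has tempered length, and its edges are rapid by \eqref{eq-tame}.
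\endproof

For $\mu \geq 1$, let $|g|_{R,\mu}$ be the norm $\|\cdot\|_R$ of $x \mapsto \mu g(x/\mu)$. For a chain, take the maximum over its edges.

\begin{lemma}\label{lem-step}
There are constants $C$ and $C_R$ such that, for each small $\delta>0$, there exist $R_{\delta}$ and $\e_{\delta}>0$ with the following property. Let $z$ be a $2$-cycle of length $L$ of diffeomorphisms supported in $B$. Let $\e \leq \e_{\delta}$ and $1 \leq A_0 \leq A_1 \leq \cdots$, and suppose that
$$ |z|_{R,\mu} \leq A_R\, \e^2 \ \ \mbox{for all $R$}, \qquad A_{R_{\delta}}\, \e \leq 1 .$$
Put $\mu' = \mu\e^{-2\delta}$. Then $z = z' + \partial y$, where $z'$ and $y$ have length at most $L(\mu')^C$, are supported within $C/\mu$ of the support of $z$, and satisfy
$$ |z'|_{R,\mu'} \leq C_RA_R\, \e^4 , \qquad |y|_{R,\mu'} \leq C_RA_R\, \e^{1/10} \qquad \mbox{for all $R$.} $$
\end{lemma}
\proof
We use coordinates rescaled by $\mu$. Put $\lambda = \e^{-\delta}$ and $r = \lceil 10/\delta\rceil$.

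\emph{Step 1.} We claim that $z$ bounds a $3$-chain of length at most $L\mu^C\lambda$ in a complex whose edges are labeled by diffeomorphisms $g_{ab}$, with the following properties. The labels extend those of $z$, have $C^{r+100}$-norm at most $\e^{1/5}$, and are supported within a bounded distance of the support of $z$. For each triangle, the error $\rho_{abc} = g_{ac}(g_{ab}g_{bc})^{-1}$ has $C^0$-norm at most $\e^{10}$.

We begin with Thurston's fragmentation \cite{Mather76}. Take a partition of unity $\chi_1, \ldots, \chi_N$ near the support, by translates of a fixed bump function, with $N = O(\mu^n)$. The vertices of the $N$-fold edgewise subdivision of a straight $p$-simplex $g_t$ are the monotone maps $\vartheta \colon \{1, \ldots, N\} \to \{0, \ldots, p\}$. Assign to $\vartheta$ the inverse of the diffeomorphism $x \mapsto g_{t(x)}^{-1}(x)$, where $t(x)$ is the barycenter of the vertices $\vartheta(\alpha)$ with weights $\chi_{\alpha}(x)$. This is compatible with faces and with right multiplication. It replaces $z$ by a homologous cycle, each simplex of which is supported in two balls of bounded radius. The homology has length $O(LN^2)$, and norms are multiplied by constants.

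Suppose that the claim fails for all choices of $R_{\delta}$ and $\e_{\delta}$. Take counterexamples $z_i$ with $|z_i|_{i,\mu_i} \leq \e_i \to 0$. Give the cells of the fragmented cycles the weight $1/\e_i$. After translations, they form families in $\cG_1$, on one ball or on two disjoint balls of bounded radius.

Since $V_1 = V_2 = 0$, we can apply Proposition~\ref{prop-finite} cellwise. First fill each edge $\sigma$ by a chain $h\sigma$ supported near it. Then, for each triangle $\sigma$, fill $\sigma - h\partial\sigma$ in one or two larger balls. The fillings have subpolynomial length and lie in $\cG_{1/4}/\cG_{11}$. Join the complexes which carry them by mapping cylinders, so that no labels need to be identified. For large $i$ this gives a complex as in the claim, which is a contradiction.

\emph{Step 2.} Smooth every new label, by convolution at the scale $1/\lambda$ with a Schwartz kernel whose higher moments vanish, followed by a cut-off at unit scale. This changes it by at most $\e^{10}$ in the $C^0$-norm. Its $C^R$-norm becomes at most $C_R\e^{1/5}\lambda^R$ for all $R$, with $C_R$ independent of $\delta$.

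For each label $a$, old or new, truncate the formal logarithm of $a$ at order $50$, and smooth it in the same way. This gives a vector field with the same bounds, whose flow satisfies $a = a'\phi^1$ with $\|a'\|_0 = O(\e^{10})$.

Let $\rho$ be a word of bounded length in the labels and these flows, with $\|\rho\|_0 = O(\e^{10})$. By \eqref{eq-tame}, $\|\rho\|_q \leq C_qA_q\lambda^q$ for all $q$, and $\|\rho\|_r$ is bounded in terms of $\delta$. Rescaling by $\lambda^2$ multiplies the $q$-th derivative by $\lambda^{2-2q}$. For $q \geq r$, the result is at most $C_qA_q\lambda^2\e^{10}$. For $q<r$, interpolation between $0$ and $r$ bounds it by a constant depending on $\delta$, times $\lambda^2\e^{10}$. For $\e_{\delta}$ small, we obtain
\begin{equation}\label{eq-error}
 |\rho|_{R,\mu'} \leq C_RA_R\, \e^9 \quad \mbox{for all $R$.}
\end{equation}

\emph{Step 3.} Assign to each triangle the bar chain $[g_{ab}|g_{bc}] + [\rho_{abc}|g_{ab}g_{bc}]$. On the triangles of $z$ the second term is degenerate. So $z$ is the sum of the chains assigned to the boundaries of the tetrahedra. In the free group on the edges of a tetrahedron,
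$$ \rho_{023}\,\rho_{012} = \rho_{013} \cdot {}^{g_{01}}\!\rho_{123} .$$
Hence the chain assigned to its boundary is homologous, by a universal $3$-chain, to $\pm\Cyl(g_{01},\rho_{123})$ plus two triangles whose edges satisfy \eqref{eq-error}.

Write $g_{01} = a'\phi^1$, use \eqref{eq-cyl1}, and apply doubling with $2^l \approx \e^{-4}$. Let $z'$ be the resulting cycle. By \eqref{eq-tame} and \eqref{eq-error}, its edges have norm at most $C_RA_R\e^4$. The edges of the homology $y$ are bounded words in these edges, the labels and the flows. So they have norm at most $C_RA_R\lambda^2\e^{1/5}$. Doubling multiplies lengths by $O(\log(1/\e))$.
\endproof

Give $J \times \mN$ the weight $w(j) + m$. Let $s$ denote the push-forward of chains along $(j,m) \mapsto (j,m+1)$, and identify $J$ with $J \times \{0\}$.

\begin{prop}\label{prop-two}
For each cycle $u \in \Sigma_J C_2(\cK)$, there is a cycle $U \in \Sigma_{J \times \mN} C_2(\cK)$ such that $U - sU$ is homologous to $u$.
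\end{prop}
\proof
Let $z_0 = u$ and $\mu_0 = w$. Choose a rapid function $\e_0$ and constants $A_R$ with $|z_0|_{R,\mu_0} \leq A_R\e_0^2$. Put $\e_{l+1} = \e_l^2$. For each $j$ of large weight, apply Lemma~\ref{lem-step} repeatedly, to obtain $z_l = z_{l+1} + \partial y_l$ with
$$ |z_l|_{R,\mu_l} \leq C_R^l A_R\, \e_l^2 .$$
For fixed $R$, the factor $C_R^l$ is at most a power of $\log(1/\e_l)$. So for each $\delta$, the hypotheses of the lemma hold as soon as $\e_l$ is small enough, uniformly in $j$ and $l$. We may therefore use values $\delta = \delta(\e_l)$ which tend to zero with $\e_l$, so slowly that $\mu_{l+1} \geq 2\mu_l$. The supports then stay in a compact subset of $B$.

As $\log(1/\e_l)$ grows geometrically, $\mu_l$ is subpolynomial in $1/\e_l$, and so are the lengths of $z_l$ and $y_l$. Choose integers $0 = m_0 < m_1 < \cdots$, depending on $j$ and subpolynomial in $1/\e_l$, such that $m_{l+1}$ bounds the lengths of $z_{l+1}$ and $y_l$. Set $U_{j,m} = z_l$ for $m_l \leq m < m_{l+1}$, and place $y_l$ at $m = m_{l+1}$. The lengths are tempered. All norms at stage $l$ are at most $\e_l^{1/10 - o(1)}$, while $w(j) + m_{l+1} = \e_l^{-o(1)}$. So the edges are rapid.
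\endproof

\section{Completeness of the invariants}\label{sec-proof}

We now prove Theorem~\ref{thm-families}. Fix $1 \leq k \leq n+1$ and assume \eqref{eq-hyp}. Fix an index set $I_0$, and let $I \to I_0$ be summable. Recall that $H = H_k(\cK_0)$.

\subsection{Summing thin cycles}
Let $W$ be a family of proper subspaces, with coordinates $(y,s) \in W \times W^{\perp}$. Consider the families of maps of the form
$$ (y,s) \mapsto (g(y), \lambda s + f(y)) + \kappa(y,s) ,$$
defined on a tube $|y| < 1 + \eta$ with $\eta>0$ fixed. Here $g$, $f$ and $\lambda-1$ are small, and $\kappa$ is rapid, uniformly on the tube. Their germs along $|y| \leq 1$ form a group $\cB_W$, in which $\cK$ is normal. Let $\cB^0_W$ be the subgroup where $f=0$, in which $\cK_W$ is normal. For $W' \subset W$, restriction gives homomorphisms $\cB_{W'} \to \cB_W$ and $\cB^0_{W'} \to \cB^0_W$.

If $e_a \in W$, then the tube misses all the copies of $B$ on which $\pi_a$ acts. So an element of $A_W$ acts on the tube by $\pi_0$, and $\pi_0 - {\rm id}$ depends only on $y$. Thus restriction defines a homomorphism $\hG_W \to \cB_W$, which is the identity on $\cK$. We obtain maps
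$$ T = T(\hG,\cK) \ \longleftarrow \ T' = \hocolim T(\hG_W,\cK) \ \longrightarrow \ T'' = \hocolim T(\cB_W,\cK) .$$
By Lemma~\ref{lem-control}(1), $L\Sigma = \Sigma$ on these complexes.

\begin{lemma}\label{lem-squeeze}
The complex $T''$ is $k$-connective, and $H_k(\Sigma T'') = \Sigma H$.
\end{lemma}
\proof
By Proposition~\ref{prop-move} and \eqref{eq-HS}, the complex $\hocolim T(\cB^0_W,\cK_W)$ has no homology presheaves below degree $k$, and has $H$ in degree $k$. By Lemma~\ref{lem-control}(2), it remains to show that $T(\cB^0_W,\cK_W) \to T(\cB_W,\cK)$ is an equivalence.

Take a relative cycle, and a slow scale $\ell$ for the finitely many rapid families involved in it. Conjugate by $(y,s) \mapsto (y, e^{-t}s)$, for $0 \leq t \leq \log(1/\ell)$. This fixes $g$ and $\lambda$, multiplies $f$ by $e^{-t}$, and keeps the rapid terms rapid. At the end $f$ is rapid, and the elements of $\cK$ have been moved into $\cK_W$.

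Divide this deformation into steps of length at most $1/w$. Their number is tempered, and each is conjugation by an element of $\cB^0_W$. The sum of the corresponding prism operators preserves both complexes, and deforms the relative cycle into the subcomplex.
\endproof

Proposition~\ref{prop-sum} defines a homomorphism $\Sigma H \to H(I_0)$. For $u \in H(J)$ and a tempered family $a \geq 0$ of integers, repeat each index $j$ exactly $a_j$ times, and apply $S$. Additivity over partitions shows that this is well-defined. We obtain
$$ \Theta \colon H_k(\Sigma T') \to H_k(\Sigma T'') \to H(I_0) .$$
By construction, $\Theta$ commutes with push-forward along maps of index sets over $I_0$ which have tempered fibers and change weights by a bounded factor.

Suppose that $k = n+1$. On a thin chain, the integrand of $\gv$ has compact support in $B$, and its integral is rapid. So $\gv$ defines compatible cocycles on $\Sigma T$, $\Sigma T'$ and $\Sigma T''$, taken to be zero on the terms indexed by chains $W_0 \subset \cdots \subset W_p$ with $p>0$. We call the sum of $\gv$ along the fibers of $I \to I_0$ the \emph{total value}. By Proposition~\ref{prop-sum}, $\gv \circ \Theta$ is the total value.

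\begin{prop}\label{prop-descend}
The cone of $T' \to T$ is $(n+2)$-connective, and $\Theta$ factors through the surjection $H_k(\Sigma T') \to H_k(\Sigma T)$.
\end{prop}
\proof
By Shapiro's lemma, the cone is quasi-isomorphic to the kernel of the map $C(\hG;P) \to C(\hG/\cK;P)$ of bar complexes with coefficients in $P$. The Hochschild--Serre construction gives this kernel a filtration, up to natural quasi-isomorphism, whose $l$-th piece is
$$ \mZ[(\hG/\cK)^l] \otimes P \otimes \widetilde C(\cK) , \quad \mbox{shifted up by $l$.} $$

Take a cycle of $\Sigma(P \otimes \widetilde C(\cK))$, and complexes carrying its two factors. By Proposition~\ref{prop-waves}, the map from the first complex to $P$ is cellwise homotopic to one which vanishes below degree $n$, and so takes $n$-cells to cycles. By Proposition~\ref{prop-one}, the same holds for the second complex, with $2$ in place of $n$. So $P \otimes \widetilde C(\cK)$ is $(n+2)$-connective, and by Lemma~\ref{lem-control}(2) the cone is too. This proves the proposition for $k \leq n$.

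The argument also shows that the homology of the cone in degree $n+2$ is generated by push-forwards of products $c \times u$. Here $J \in \cI_I$, the factor $c$ is an $n$-cycle of $\Sigma_J P$, and $u$ is a $2$-cycle of $\Sigma_J C(\cK)$. For $k = n+1$, we must show that $\Theta$ vanishes on the image $\partial(c \times u)$ of such a class under the connecting map.

We work over $J \times \mN$, with one change in the conventions. Families are now identified when they agree for large $w(j)$, and ``small'' refers to the weight $w(j)$. The terms ``rapid'' and ``tempered'' refer to $w(j)+m$, as before. The hypothesis \eqref{eq-hyp} holds for such families, by a direct limit over the sets $\{w(j) \geq w_0\}$. The only property of small families used in the construction of $\Theta$ is that they tend to the identity in $C^{\infty}$. So $\Theta$ is defined in this setting, agrees with the earlier map on $J \times \{0\}$, and satisfies $\Theta s = \Theta$.

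With this convention, $c$ pulls back to a cycle over $J \times \mN$. Let $U$ be given by Proposition~\ref{prop-two}. Then $c \times u$ is homologous to $(1-s)(c \times U)$, and therefore
$$ \Theta\,\partial(c \times u) = \Theta\,(1-s)\,\partial(c \times U) = 0 . \qedhere $$
\endproof

\subsection{Proof of Theorem~\ref{thm-families}}
Take $I = I_0 \times \mN$. A thin cycle of $\cG$ maps to $\Sigma T$, so $\Theta$ is defined on it by Proposition~\ref{prop-descend}, and $\Theta s = \Theta$.

\emph{Vanishing and injectivity.} Let $z$ be a $k$-cycle of $\cK_0(I_0)$ with $\omega_k(z) = 0$. Placed at $m=0$, it is a thin cycle, and $\Theta(z) = [z]$. We show that this class is zero.

Set $Z_{i,m} = {\rm Sd}^{\lfloor \log(m+1) \rfloor} z_i$. The length of $Z$ is tempered and its edges are small, so $Z$ is a cycle of $\Sigma C_k(\cG)$. The subdivision homotopies give
$$ (1-s)Z = z + \partial h .$$
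Each simplex of $h$ lies in a straight $k$-simplex, so $\omega_{k+1}(h) = 0$.

Since $\omega_k(Z) = 0$, Proposition~\ref{prop-infinite} gives a chain $F \in \Sigma C_{k+1}(\cG)$ such that $r = Z - \partial F$ is thin. By the second part of that proposition, we can add to $F$ a cycle modulo $\cK$ so that $\omega_{k+1}(F)$ is rapid. The chain $y = (1-s)F - h$ then satisfies
$$ \partial y = z - (1-s)r .$$
So $y$ is a cycle modulo $\cK$, and $\omega_{k+1}(y)$ is rapid. By Proposition~\ref{prop-infinite} again, $y$ is the sum of a boundary and a thin chain. Hence $z$ is homologous to $(1-s)r$ through a thin chain, and
$$ [z] = \Theta(z) = \Theta(r) - \Theta(sr) = 0 .$$
For $k \leq n$ this proves \eqref{eq-hyp} at the next stage. For $k = n+1$ it proves that $\gv$ is injective.

\emph{Surjectivity.} Let $k = n+1$, and let $x$ be a rapid family in $V$ over $I_0$. By Proposition~\ref{prop-infinite}, there is a chain $e \in \Sigma C_{n+1}(\cG)$ such that $\partial e$ is thin and $\gv(e_{i,m}) - x_i$ is rapid on $I$. The value of $\gv$ on $(1-s)e$ is rapid. So $(1-s)e$ is the sum of a boundary and a thin chain $t$. The total value of $t$ is
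$$ \lim_{m \to \infty} \gv(e_{i,m}) = x_i .$$

As $\partial t = (1-s)\partial e$, the pair $(t, \partial e)$ defines a class of degree $n+1$ in the cone of $1-s$ on $\Sigma T$. The total value vanishes on the image of $1-s$, so it is a cocycle on this cone, and on the corresponding cones for $\Sigma T'$ and $\Sigma T''$. By Proposition~\ref{prop-descend}, the class lifts to the cone for $\Sigma T'$. Map the lift to the cone for $\Sigma T''$. By Lemma~\ref{lem-squeeze}, the result comes from an element of $\Sigma H$, whose total value is $x$. Its sum is a class in $H(I_0)$ on which $\gv$ equals $x$.

This proves Theorem~\ref{thm-families}, and with it Theorem~\ref{thm-main}. \qed

\begin{thebibliography}{99}

\bibitem{BH} R.~Bott and A.~Haefliger, \emph{On characteristic classes of $\Gamma$-foliations}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem{BS} R.~Bott and G.~Segal, \emph{The cohomology of the vector fields on a manifold}, Topology 16 (1977).

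\bibitem{CT} G.~Corti\~nas and A.~Thom, \emph{Comparison between algebraic and topological $K$-theory of locally convex algebras}, Adv. Math. 218 (2008).

\bibitem{Fuks} D.~B.~Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, New York, 1986.

\bibitem{Getzler} E.~Getzler, \emph{Lie theory for nilpotent $L_{\infty}$-algebras}, Ann. of Math. 170 (2009).

\bibitem{GV} C.~Godbillon and J.~Vey, \emph{Un invariant des feuilletages de codimension $1$}, C. R. Acad. Sci. Paris 273 (1971).

\bibitem{Hae71} A.~Haefliger, \emph{Homotopy and integrability}, in Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971.

\bibitem{Hae76} A.~Haefliger, \emph{Sur la cohomologie de l'alg\`ebre de Lie des champs de vecteurs}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem{HRT} S.~Haller, T.~Rybicki and J.~Teichmann, \emph{Smooth perfectness for the group of diffeomorphisms}, J. Geom. Mech. 5 (2013); arXiv:math/0409605.

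\bibitem{Heitsch} J.~Heitsch, \emph{Independent variation of secondary classes}, Ann. of Math. 108 (1978).

\bibitem{Hurder} S.~Hurder, \emph{The Godbillon measure of amenable foliations}, J. Differential Geom. 23 (1986).

\bibitem{HL} S.~Hurder and R.~Langevin, \emph{Dynamics and the Godbillon-Vey class of $C^1$ foliations}, arXiv:1403.0494.

\bibitem{Mather71} J.~Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem{Mather76} J.~Mather, \emph{On the homology of Haefliger's classifying space}, in Differential topology (Varenna, 1976), Liguori, Naples, 1979.

\bibitem{Meigniez} G.~Meigniez, \emph{On the Haefliger-Thurston conjecture}, arXiv:2103.13897.

\bibitem{Nariman} S.~Nariman, \emph{On flat manifold bundles and the connectivity of Haefliger's classifying spaces}, arXiv:2202.00052.

\bibitem{NY} S.~Nariman and M.~Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

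\bibitem{Rasmussen} O.~H.~Rasmussen, \emph{Continuous variation of foliations in codimension two}, Topology 19 (1980).

\bibitem{Scholze} P.~Scholze, \emph{Lectures on analytic geometry} (joint work with D.~Clausen), Bonn, 2020.

\bibitem{Sullivan} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem{SW} A.~Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. 136 (1992).

\bibitem{Th72} W.~Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem{Th74a} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{Th74b} W.~Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. 49 (1974).

\bibitem{Tsuboi} T.~Tsuboi, \emph{On the foliated products of class $C^1$}, Ann. of Math. 130 (1989).

\end{thebibliography}

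\end{document}
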